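\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cC}{\mathcal{C}}
\title{Higher ranks of subgroups in \\ special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a subgroup of index $i$ in $\SL_n(\Z)$ has a classifying space whose number of cells of dimension at most $n-2$ is polylogarithmic in $i$. For principal congruence subgroups of prime power level, this number is bounded in terms of $n$ alone. In particular, for $n \geq 4$ these congruence subgroups have presentations with boundedly many generators and relations. The dimension $n-2$ is best possible. In the same range, we obtain polylogarithmic bounds on the Betti numbers over every field and on the logarithm of the torsion in homology. This is a strong form of a theorem of Ab\'ert, Bergeron, Fraczyk, and Gaboriau.
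\end{abstract}

\section{Introduction}

For a positive integer $k$, define the $k$-\textbf{rank} $d_k(G)$ of a group $G$ to be the least number of cells of dimensions $1,\dots,k$ in a $K(G,1)$ with one vertex. Thus $d_1(G)$ is the usual rank, and $d_2(G)$ is the least total number of generators and relations in a presentation. We put
\begin{equation}
\Gamma_n(N) = \mathrm{Ker}\big(\SL_n(\Z) \to \SL_n(\Z/N\Z)\big),
\end{equation}
and write $\omega(N)$ for the number of primes dividing $N$.

Shusterman \cite{Sh} proved that a boundedly generated group has arbitrarily deep finite index subgroups of bounded rank, and that the rank of a normal subgroup is at most logarithmic in its index. For the basic example, $\SL_n(\Z)$ with $n \geq 3$, the rank is well understood. The groups $\Gamma_n(N)$ have bounded rank \cite{SuV}, every finite index subgroup contains one of rank $2$ (\cite{Me}, following \cite{SV} and answering a question of Lubotzky), and essentially optimal bounds for all nonuniform higher rank lattices are given in \cite{LSl}.

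Much less is known about relations and higher cells. Ab\'ert, Bergeron, Fraczyk, and Gaboriau \cite{ABFG} showed that $d_{n-2}$ is sublinear in the index along Farber sequences in $\SL_n(\Z)$. They proved the same for the logarithm of the torsion in homology in degrees at most $n-2$. Their estimates for $\Gamma_n(N)$ save a power of $N$, but remain positive powers of the index. We show that in this whole range the higher ranks behave much as the ordinary rank does.

\begin{theorem} \label{FirstThm}
For every $n \geq 3$ there is a constant $C$ such that for all $N$,
\begin{equation}
d_{n-2}(\Gamma_n(N)) \leq C(1+\omega(N))^C.
\end{equation}
\end{theorem}

For example, all the groups $\Gamma_4(p^e)$ can be presented with the same number of generators and relations. The theorem fails in dimension $n-1$, and for $n \geq 4$ some dependence on $\omega(N)$ is necessary (see Section \ref{SecLB}). For arbitrary subgroups we get the following.

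\begin{theorem} \label{SecondThm}
For every $n \geq 3$ there is a constant $C$ such that every subgroup $L \leq \SL_n(\Z)$ of finite index $i$ satisfies
\begin{equation} \label{CellEq}
d_{n-2}(L) \leq C(1+\log i)^C
\end{equation}
and, for $j \leq n-2$,
\begin{equation} \label{TorEq}
\log |H_j(L,\Z)_{\mathrm{tors}}| \leq C(1+\log i)^C.
\end{equation}
\end{theorem}

The bound \eqref{CellEq} also applies to $\dim H_j(L,K)$ for every field $K$ and $j \leq n-2$. Along the way we show that $\SL_n(\Z)$ acts trivially on its completed mod $\ell$ cohomology in degrees at most $n-2$ (Proposition \ref{HomProp}). Homological results of this kind, for $n$ large compared with the degree, are due to Charney \cite{Ch}, Calegari and Emerton \cite{CE}, and Calegari \cite{Ca}. They give no upper bound on the number of relations. As far as we know, the bounds on $d_k$ with $k \geq 2$ are new even for very large $n$. We do not optimize $C$, and we do not treat other arithmetic groups.

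The proof approximates $B\Gamma_n(N)$ by a union of boundedly many nilmanifolds. We allow the level to change from $N$ to $cN^e$, and the number of nilmanifolds to increase, as long as this is done independently of $N$. With this freedom, the error of the approximation turns out to consist of trivial modules with few generators.

Several ideas come from algebraic $K$-theory. The approximation is a variant of Volodin's space \cite{Vo}, and our main lemma is an analogue for congruence subgroups of Suslin's stability theorem \cite{Su}. The use of opposite unipotent radicals is familiar from work on excision \cite{SW} and from \cite{CE}. Proposition \ref{AbProp} is a version of the centrality of $K_2$, proved by van der Kallen \cite{vdK} and treated with pro-groups by Voronetsky \cite{Vor}. The final step is a quantitative form of the finiteness criteria of Wall \cite{Wa} and Brown \cite{Br}.

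\section{Preliminaries}

We say that a quantity is \textbf{bounded} if it has a bound independent of $N$. By \textbf{few} we mean at most $C(1+\omega(N))^C$, with $C$ independent of $N$. Replacing $N$ by $cN^e$, for fixed $c$ and $e$, does not change this notion.

For $m \geq 3$, the group $\SL_m(\Z)$ is perfect and has a classifying space with finite skeleta. The normal closure of the elementary matrix $e_{12}(N)$ is $\Gamma_m(N)$ \cite{BMS}, and by \cite{Ti} it follows that
\begin{equation} \label{TitsEq}
\Gamma_m(N^2) \leq \langle e_{ij}(N) : i \neq j \rangle.
\end{equation}
If $M \mid M' \mid M^2$, then $\Gamma_m(M)/\Gamma_m(M')$ is abelian of rank less than $m^2$. Hence $d_1(\Gamma_m(N))$ is bounded.

If $H \lhd G$, there is a $K(G,1)$ whose cells correspond to the products of the cells of a given $K(H,1)$ and $K(G/H,1)$ (see \cite[Section 7.1]{Ge}). In particular, for fixed $c,e,k$,
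\begin{equation} \label{QuotEq}
d_k\big(\Gamma_m(N)/\Gamma_m(cN^e)\big) \text{ is bounded.}
\end{equation}

\subsection*{Complexes}

A $(k,r)$-\textbf{complex} is a nonnegatively graded complex of free $\Z G$-modules with at most $r$ basis elements in degrees at most $k$. Factorizations are understood in the derived category.

\begin{proposition} \label{WallProp}
If $d_2(G) \leq r$ and the identity of $\Z$ factors through a $(k,r)$-complex $P$, then $d_k(G) \leq k^2r$.
\end{proposition}

\begin{proof}
Start with a presentation complex. Suppose that the $(j-1)$-skeleton has been built, where $3 \leq j \leq k$, and let $D$ be the chain complex of its universal cover. The cone of $D \to \Z$ has only one homology module, namely $H_{j-1}(D)$ in degree $j$. This cone is a retract of the cone of $D \to \Z \to P$, so $H_{j-1}(D)$ is a quotient of $D_{j-1} \oplus P_j$. By the Hurewicz theorem, $\mathrm{rank}(D_{j-1})+r$ cells of dimension $j$ suffice.
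\end{proof}

\begin{proposition} \label{ExtProp}
Let $A_s \to B_s \to C_s$, for $s=0,1,2$, be exact triangles, each mapping to the next. If $C_0 \to C_1$ and $A_1 \to A_2$ factor through $(k,r)$-complexes $P$ and $P'$, then $B_0 \to B_2$ factors through a $(k,2r)$-complex.
\end{proposition}

\begin{proof}
The map $B_0 \to B_1$ factors through the homotopy pullback $B'$ of $B_1 \to C_1 \leftarrow P$, which is an extension of $P$ by $A_1$. The map $B' \to B_2$ factors through the homotopy pushout of $B' \leftarrow A_1 \to P'$, which is an extension of $P$ by $P'$.
\end{proof}

\subsection*{Systems}

A \textbf{system} is a family $M(t,N)$, indexed by pairs of positive integers, with compatible transition maps $M(t,N') \to M(t',N)$ for $t \leq t'$ and $N \mid N'$. We say that the transition maps \textbf{eventually} have some property if for every $t$ there are $t',c,e$ such that
\begin{equation} \label{TransEq}
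M(t,cN^e) \longrightarrow M(t',N)
\end{equation}
has this property for all $N$. A system of abelian groups is \textbf{null} if its transition maps are eventually zero. It is \textbf{small} if their images eventually have few generators (with constants depending on $t$). Both classes are closed under subsystems, quotients, and extensions.

We work modulo null systems. Formally, take the systems of countable abelian groups that do not depend on $t$, form the Serre quotient by the null ones, and let $\cC$ be the category of ind-objects of this quotient. It is an abelian category with exact filtered colimits. Taking the colimit over $t$ is an exact functor from systems to $\cC$, which kills precisely the null systems. Compatible natural maps $M(t,cN^e) \to M'(t',N)$ define morphisms in $\cC$. An infinite direct sum is represented by an exhaustion by finite sums, indexed by $t$.

We regard $\Gamma_m$ as a system of groups. Tensor products, Tor, induction from a subgroup, and group homology are taken separately for each $(t,N)$. They take null systems to null systems, and so may be used in $\cC$. A system of groups $H$ acts \textbf{trivially} on $M$ if the system spanned by the elements $hx-x$ is null. This means that $M$ is isomorphic in $\cC$ to its system of coinvariants. In the same sense, we speak of $H$ \textbf{fixing} a subobject.

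\subsection*{Volodin spaces}

For a complete flag $F$ in $\Q^m$, let $U_F(N)$ be the group of unipotent elements of $\Gamma_m(N)$ preserving $F$. Choose an exhaustion of the set of flags by finite sets $\Phi_t$, each containing the coordinate flags. Let $V_m(t,N)$ be the simplicial set of tuples $(g_0,\dots,g_q)$ in $\Gamma_m(N)$ for which
\begin{equation}
g_0^{-1}g_1, \dots, g_0^{-1}g_q \in U_F(N) \quad \text{for some } F \in \Phi_t.
\end{equation}
The choice of exhaustion makes no difference in $\cC$, and we enlarge $\Phi_t$ when convenient.

The group $\Gamma_m(N)$ acts freely on $V_m(t,N)$ by left translation, with quotient
\begin{equation} \label{XEq}
X_m(t,N) = \bigcup_{F \in \Phi_t} BU_F(N) \subseteq B\Gamma_m(N).
\end{equation}
Every intersection of the spaces $BU_F(N)$ classifies a torsion-free nilpotent group of Hirsch length less than $m^2$. By gluing, for fixed $t$ the space $X_m(t,N)$ is homotopy equivalent to a complex with boundedly many cells.

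We use two further symmetries. An element of $\GL_m(\Q)$ conjugates $V_m(t,cN)$ into $V_m(t',N)$ for suitable $c,t'$. So $\GL_m(\Q)$ acts by conjugation on the chain complex $C_*(V_m)$ in $\cC$. The inverse transpose $\theta$ acts as well. Throughout, $\Gamma_m$ and its subgroups act by translation, while $\GL_m(\Q)$ and its subgroups act by conjugation.

Let $Y$ be the union of $V_1 \subseteq V_2 \subseteq \cdots$, viewed as a system by letting the size of the matrices grow with $t$. Put
\begin{equation}
R_m^q = H_q(Y,V_m) \in \cC, \qquad \text{so that} \quad \varinjlim_m R_m^q = 0.
\end{equation}
By \eqref{TitsEq}, $H_0(V_m) \cong \Z$ for $m \geq 3$. Hence $R_m^0=0$ for all $m$.

For a subspace $E \subseteq \Q^m$, let $P_E \leq \Gamma_m$ be its pointwise stabilizer, and let $V^E \subseteq V_m$ consist of the simplices with all vertices in $P_E$. Let $U_E(\Q) \cong \mathrm{Hom}(\Q^m/E,E)$ be the group acting trivially on $E$ and on $\Q^m/E$, and put $U_E = U_E(\Q) \cap \Gamma_m$. We call $E$ \textbf{standard} if it is spanned by the last $d$ basis vectors for some $d$. In this case $P_E = \Gamma_{m-d} \ltimes U_E$.

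\begin{proposition} \label{TrivProp}
Let $E \subseteq \Q^m$ be standard of dimension $d$. In $\cC$:
\begin{enumerate}
\item[(a)] The inclusion $V_{m-d} \subseteq V^E$ is an isomorphism on homology.
\item[(b)] The groups $\GL(E)$, $U_E(\Q)$, and $U_E$ act trivially on $H_q(V^E)$ and on $H_q(Y,V^E) \cong R^q_{m-d}$.
\item[(c)] If $m \geq 3$, then $\Gamma_m$ and $\GL_m(\Q)$ fix the images of $H_q(V_{m-1}) \to H_q(V_m)$ and of $R^q_{m-1} \to R^q_m$.
\end{enumerate}
The same holds with coefficients in $\F_\ell$.
\end{proposition}

\begin{proof}
Images and preimages of unipotent groups under $P_E \to \Gamma_{m-d}$ are unipotent. So, up to enlarging $\Phi_t$, the simplices of $V^E$ are all the tuples in $P_E$ that project to simplices of $V_{m-d}$. The set of these is the product of $V_{m-d}$ with the contractible simplicial set of all tuples in $U_E$. This proves (a). The three groups in (b) leave the projection unchanged, so they act trivially on $H_q(V^E)$.

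Take $d=1$ and $m \geq 3$. The image of $H_q(V_{m-1})$ in $H_q(V_m)$ is $\theta$-invariant, so it is also fixed by $\theta U_E(\Q)$ and $\theta U_E$. Now $\GL(E)$, $U_E(\Q)$, and $\theta U_E(\Q)$ generate $\GL_m(\Q)$. By \eqref{TitsEq}, $U_E(N)$ and $\theta U_E(N)$ generate a group containing $\Gamma_m(N^4)$. This gives the first half of (c). Passing to the union, every $\Gamma_m$ and $\GL_m(\Q)$ acts trivially on $H_q(Y)$.

For general $d$, there is an exact sequence $0 \to R' \to R^q_{m-d} \to R'' \to 0$, where $R'$ is a quotient of $H_q(Y)$ and $R'' \subseteq H_{q-1}(V_{m-d})$. A group acting trivially on $R'$ and $R''$ acts through the abelian group $\mathrm{Hom}(R'',R')$. The finitary special linear group over $\Q$ on the coordinates after $m-d$ is perfect, so it acts trivially on $R^q_{m-d}$. On any given $V_b$, an element of $\GL(E)$ agrees with an element of this group, since we can correct the determinant in a coordinate after $b$. Thus $\GL(E)$ acts trivially.

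The action of $U_E$ is given by a pairing $\chi \colon U_E \otimes R'' \to R'$. The scalar $2 \in \GL(E)$ doubles $U_E$ and fixes $R'$ and $R''$. So $2\chi=\chi$, and $\chi=0$. The same argument applies to $U_E(\Q)$. This completes (b), and the second half of (c) now follows like the first.
\end{proof}

Choose an exhaustion of the set of lines in $\Q^m$ by finite sets $\Lambda_t$, with $\Lambda_t$ containing the line of each flag in $\Phi_t$. Let $W_m(t,N)$ be the nerve of the covering of $\Gamma_m(N)$ by the cosets $gP_\lambda(N)$, $\lambda \in \Lambda_t$. Its $p$-simplices are
\begin{equation} \label{WEq}
(\lambda_0,\dots,\lambda_p;\ gP_E(N)), \qquad E = \lambda_0 + \dots + \lambda_p,
\end{equation}
with repetitions allowed. A simplex is determined by its sequence of vertices.

\begin{proposition} \label{WProp}
The reduced homology of $W_m$ is null in degrees at most $m-3$. If $m \geq 4$, the transition maps of $W_m$ eventually make all loops contractible.
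\end{proposition}

\begin{proof}
We claim that for all $t,r$ there are $t',c$ such that any $r$ simplices of $W_m(t,cN)$, each with at most $m-2$ vertices, have a common cone vertex in $W_m(t',N)$.

Granting this, we construct a chain contraction $h$ of a transition map, one degree at a time, with each $h(\sigma)$ involving boundedly many simplices. Indeed, $\sigma - h(\partial \sigma)$ is then a cycle with boundedly many simplices, and we let $h(\sigma)$ be a cone over it. For loops, join each vertex to a base vertex by a path of length two, and cone off the pentagon arising from each edge.

To prove the claim, choose a primitive $b \in \Z^m$ outside all the subspaces $E$ spanned by at most $m-2$ lines of $\Lambda_t$, and choose $t'$ with $\Q b \in \Lambda_{t'}$. For each such $E$ write $b = b_E + \delta b'$, where $b_E \in E \cap \Z^m$ and $b' \in \Z^m$ is primitive modulo $E$. Let $c$ be divisible by $r!$ and by all the numbers $\delta^2$. As $E$ has codimension at least two, the orbit $P_E(N)b'$ consists of all the vectors that are congruent to $b'$ modulo $N$ and primitive modulo $E$.

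Suppose that our simplices have cosets $g_jP_{E_j}(cN)$, and put $A_j = g_j(E_j \cap \Z^m)$. It suffices to find $v \equiv b \pmod{cN}$ such that
\begin{equation} \label{SieveEq}
v \notin A_j + p\Z^m \quad \text{for all } j \text{ and all primes } p \nmid cN.
\end{equation}
Indeed, we then have $g_j^{-1}v = b_{E_j} + \delta v'$ with $v' \equiv b' \pmod{cN/\delta}$. Every prime dividing $cN$ divides $cN/\delta$, so $v'$ is primitive modulo $E_j$. Thus $v \in g_jP_{E_j}(N)b$ for all $j$, and $v$ defines a common cone vertex.

Take $v_0 \equiv b \pmod{cN}$ outside all the $\Q A_j$. It violates \eqref{SieveEq} at only finitely many primes, each larger than $r$. Choose $u \in cN\Z^m$ outside every $A_j$ modulo each of these primes, and outside the proper subspaces $\Q A_j + \Q v_0$. At all but finitely many primes, every vector $v_0+su$ satisfies \eqref{SieveEq}. At each remaining prime $p \nmid cN$, each $j$ excludes at most one residue of $s$. Since $p>r$, the Chinese remainder theorem gives a suitable $s$.
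\end{proof}

\section{Main lemma}

The proof of the lemma uses the Steinberg module. For a $\Q$-vector space $E$ of dimension $d \geq 1$, take the chain complex of all tuples of lines in $E$, modulo the tuples that do not span $E$. Its homology is a free abelian group $\St(E)$, concentrated in degree $d-1$ (this is a form of the Solomon--Tits theorem, see \cite[Section 3]{LSz}). It is generated by the classes $[v_1,\dots,v_d]$ of bases. For $d \geq 2$, the group $\SL(E)$ permutes these classes transitively, and
\[
[v_1,v_2,v_3,\dots] = [v_1,v_1+v_2,v_3,\dots] + [v_1+v_2,v_2,v_3,\dots].
\]
Consequently,
\begin{equation} \label{StEq}
\St(E)_{\SL(E)} = 0 \qquad (d \geq 2).
\end{equation}

\begin{lemma} \label{MainLem}
If $q \leq m-2$, then $R_m^q = 0$.
\end{lemma}

\begin{proof}
We induct on $q$. The case $q=0$ was noted above, so let $q \geq 1$ and $m \geq q+2$. Form the double complex
\begin{equation}
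Q_{p,*} = \bigoplus_{(\lambda_0,\dots,\lambda_p)} \Ind_{P_E}^{\Gamma_m} C_*(Y,V^E), \qquad E = \lambda_0+\dots+\lambda_p,
\end{equation}
whose horizontal faces omit a line. Its total complex $Q$ has an augmentation to $C_*(Y,V_m)$, equivariant for $\Gamma_m$ and $\GL_m(\Q)$.

If we replace $C_*(Y,V^E)$ by $C_*(V^E)$, we get a resolution of $C_*(V_m)$. Indeed, over a simplex $(g_0,\dots,g_j)$ lie all the tuples from the nonempty set of lines fixed pointwise by the elements $g_0^{-1}g_s$. If instead we replace it by $C_*(Y)$, then by \eqref{WEq} we get $C_*(W_m) \otimes C_*(Y)$. So Proposition \ref{WProp} shows that
\begin{equation} \label{AugEq}
H_q(Q) \to R^q_m \text{ is onto, and is an isomorphism if } m \geq q+3.
\end{equation}

Let $F_dQ$ be the subcomplex where $\dim E \leq d$, and let $\gr_dQ = F_dQ/F_{d-1}Q$. Then
\begin{equation} \label{GrEq}
H_j(\gr_d Q) = \bigoplus_{\dim E = d} \St(E) \otimes \Ind_{P_E}^{\Gamma_m} H_{j-d+1}(Y,V^E).
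\end{equation}
The translates of $\St(E) \otimes R^{j-d+1}_{m-d}$, for the standard $E$, generate \eqref{GrEq}. By the induction hypothesis,
\begin{equation} \label{VanEq}
H_j(\gr_dQ) = 0 \quad \text{if } j \leq m-3 \text{ and } j-d+1<q.
\end{equation}

\emph{Step 1: the map $R^q_{m-1} \to R^q_m$ is onto.}
By Proposition \ref{TrivProp}(c), its cokernel $M$ carries actions of $\Gamma_m$, $\GL_m(\Q)$, and $\theta$, and $H_q(F_1Q) \to M$ is zero. We show by induction on $d$ that $H_q(F_dQ) \to M$ is zero, which suffices by \eqref{AugEq}. Since $H_q(\gr_dQ)=0$ for $d>q+1$, we may assume that $2 \leq d < m$.

By \eqref{VanEq}, $H_{q-1}(F_{d-1}Q)=0$. Hence $H_q(\gr_dQ)$ is the cokernel of $H_q(F_{d-1}Q) \to H_q(F_dQ)$, and we get an equivariant map
\[
\varphi \colon H_q(\gr_dQ) \to M.
\]
Let $E$ be standard of dimension $d$. Restrict $\varphi$ to the class of the standard basis of $E$ and to the identity coset, obtaining
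\[
f \colon R^{q-d+1}_{m-d} \to M.
\]
By Proposition \ref{TrivProp}(b), $U_E(\Q)$ fixes the image of $f$.

The key point is that $f$ commutes with $\theta$, although $\theta$ does not act on $Q$. To see this, consider the smaller double complex
\begin{equation}
Q'_{p,*} = \bigoplus_{I \subseteq \{1,\dots,m\},\ |I|=p+1} C_*(Y,V_{I^c}),
\end{equation}
where $V_{I^c}$ is the Volodin space on the coordinates in $\{1,\dots,m\} \setminus I$. It maps to $Q$, by sending $I$ to its increasing tuple of coordinate lines. Filter it by $|I|$. As in \eqref{VanEq}, we have $H_{q-1}(F_{d-1}Q')=0$. So the augmentation of $Q'$ induces a map $H_q(\gr_dQ') \to M$, and $f$ is its restriction to one summand. Now $\theta$ does act on $Q'$, preserving each summand and commuting with the augmentation. Thus $f\theta = \theta f$.

It follows that the image of $f$ is also fixed by $\theta U_E(\Q)$. It is therefore fixed by the group that these two subgroups generate, which is $\SL_m(\Q)$. In particular it is fixed by $\SL(E)$, which acts trivially on $R^{q-d+1}_{m-d}$. So the restriction of $\varphi$ to $\St(E) \otimes R^{q-d+1}_{m-d}$ is $\SL(E)$-invariant, and it vanishes by \eqref{StEq}. By equivariance, $\varphi=0$.

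\emph{Step 2: if $m \geq q+3$, the map $R^q_{m-1} \to R^q_m$ is injective.}
By Step 1 for $m-1$ and Proposition \ref{TrivProp}(c), the groups $\Gamma_{m-1}$ and $\GL_{m-1}(\Q)$ act trivially on $R^q_{m-1}$. Let $\lambda$ be the standard line. With Proposition \ref{TrivProp}(b), we see that $P_\lambda$ and the stabilizer of $\lambda$ in $\GL_m(\Q)$ act trivially on $H_q(Y,V^\lambda) \cong R^q_{m-1}$. So, by \eqref{GrEq}, the identity of this summand extends to a map
\[
\rho \colon H_q(F_1Q) \to R^q_{m-1}
\]
which is invariant under $\Gamma_m$ and $\GL_m(\Q)$.

For $d \geq 2$, \eqref{VanEq} gives an exact sequence
\[
H_{q+1}(\gr_dQ) \to H_q(F_{d-1}Q) \to H_q(F_dQ) \to 0.
\]
Every invariant map out of the first term is zero, by \eqref{GrEq}, \eqref{StEq}, and Proposition \ref{TrivProp}(b). Thus $\rho$ descends successively to each $H_q(F_dQ)$. By \eqref{AugEq}, it gives a left inverse of $R^q_{m-1} \to R^q_m$.

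All the maps $R^q_{q+2} \to R^q_{q+3} \to \cdots$ are now known to be injective. Their colimit is zero, so every term is zero.
\end{proof}

From now on we fix $n \geq 3$, and write $\Gamma, V, X$ for $\Gamma_n, V_n, X_n$.

\begin{corollary} \label{MainCor}
For $b \leq n-3$, both $\Gamma$ and $\GL_n(\Q)$ act trivially on $H_b(V,\Z)$ and on $H_b(V,\F_\ell)$.
\end{corollary}

\begin{proof}
By universal coefficients, Lemma \ref{MainLem} also holds over $\F_\ell$. With either coefficients, $H_b(V_{n-1}) \to H_b(Y)$ is onto and $H_b(V_n) \to H_b(Y)$ is an isomorphism. Apply Proposition \ref{TrivProp}(c).
\end{proof}

\section{Upper bounds}

We first bound homology, using the spectral sequence of the covering $V \to X$:
\begin{equation} \label{CLEq}
E^2_{a,b} = H_a(\Gamma,H_b(V)) \Longrightarrow H_{a+b}(X).
\end{equation}
We use the following remark several times. If $\SL_n(\Z)$ acts on an $\F_\ell$-vector space with finite orbits, and every element acts unipotently, then the action is trivial. Indeed, a perfect group has no nontrivial finite $\ell$-quotient. The same holds for $\SL_n(\Z_p)$.

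\begin{proposition} \label{HomProp}
Let $a \leq n-2$, and let $\ell$ be a prime.
\begin{enumerate}
\item[(a)] $\SL_n(\Z)$ acts trivially on $\widetilde H^a = \varinjlim_N H^a(\Gamma(N),\F_\ell)$.
\item[(b)] The factors of $\SL_n(\Z/N\Z)$ at primes other than $\ell$ act trivially on $H^a(\Gamma(N),\F_\ell)$.
\item[(c)] The group $H_a(\Gamma(N),\Z)$ has few generators.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ be a unipotent $\Q$-subgroup of $\SL_n$, and put $U(N) = U \cap \Gamma(N)$. By the binomial series for $u^{1/\ell}$, there is a $c$ such that $U(cN)$ consists of $\ell$-th powers of elements of $U(N)$. So if $U' \lhd U$ has codimension one, the system of infinite cyclic groups $U(N)/U'(N)$ has null reduced homology over $\F_\ell$. By induction on the dimension, so does $U(N)$. By \eqref{XEq} and the Mayer--Vietoris sequence, so does $X$.

Now consider \eqref{CLEq} over $\F_\ell$. By Corollary \ref{MainCor}, for $0<a \leq n-2$ the object $H_a(\Gamma,\F_\ell)$ has a finite filtration whose factors are subquotients of
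\[
H_{a-r}(\Gamma,\F_\ell) \otimes H_{r-1}(V,\F_\ell), \qquad 2 \leq r \leq a.
\]
This filtration is compatible with conjugation, which is trivial on the second factors. By induction on $a$, every element of $\SL_n(\Z)$ acts unipotently on $H_a(\Gamma,\F_\ell)$ in $\cC$, and hence on $\widetilde H^a$. This proves (a).

Fix $N$, and put $T^a = \varinjlim_s H^a(\Gamma(N^s),\F_\ell)$. Let $K$ and $K'$ be the products of the groups $\SL_n(\Z_p)$ over $p \mid N$ and over $p \nmid N$ respectively. Let $K(N) \leq K$ be the principal congruence subgroup of level $N$. We have Hochschild--Serre spectral sequences
\begin{align}
H^r(K',\widetilde H^a) &\Longrightarrow T^{r+a}, \label{HS1}\\
H^r(K,T^a) &\Longrightarrow H^{r+a}(\SL_n(\Z),\F_\ell), \label{HS2}\\
H^r(K(N),T^a) &\Longrightarrow H^{r+a}(\Gamma(N),\F_\ell). \label{HS3}
\end{align}
By (a) and \eqref{HS1}, the action on $T^a$ for $a \leq n-2$ is unipotent, and hence trivial. The factor of $K(N)$ at $p \neq \ell$ is pro-$p$, so $\SL_n(\Z_p)$ acts trivially on the relevant terms of \eqref{HS3}. This gives (b).

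In each degree, the $\F_\ell$-cohomology of $\SL_n(\Z_p)$ and of its principal congruence subgroups has dimension bounded independently of $p$, $\ell$, and the level. To see this, recall that the mod $p$ cohomology of a uniform pro-$p$ group is an exterior algebra \cite{La}, and that every Sylow subgroup of $\SL_n(\F_p)$ is an iterated extension of a number of cyclic groups bounded in terms of $n$. By the K\"unneth formula, $H^r(K,\F_\ell)$ and $H^r(K(N),\F_\ell)$ have dimension $O((1+\omega(N))^r)$. From \eqref{HS2},
\[
\dim T^a \leq \dim H^a(\SL_n(\Z),\F_\ell) + \sum_{r=2}^{a+1} \dim H^r(K,\F_\ell) \dim T^{a-r+1}.
\]
Induction and \eqref{HS3} now bound $\dim H^a(\Gamma(N),\F_\ell)$ by a polynomial in $\omega(N)$ that does not depend on $\ell$. As $H_a(\Gamma(N),\Z)$ is finitely generated, (c) follows.
\end{proof}

\begin{corollary} \label{SmallCor}
For $b \leq n-3$, the system $H_b(V,\Z)$ is small.
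\end{corollary}

\begin{proof}
We induct on $b$, using \eqref{CLEq} over $\Z$. By Corollary \ref{MainCor}, $H_b(V) \cong E^2_{0,b}$. The term $E^\infty_{0,b} \subseteq H_b(X)$ is small. It remains to check that $E^2_{r,b-r+1}$ is small for $2 \leq r \leq b+1$. Replace $H_{b-r+1}(V)$ by its coinvariants. By induction, the transition maps of this term then eventually factor through $H_r(\Gamma(N),A)$, where $A$ is a trivial module with few generators. Proposition \ref{HomProp}(c) and universal coefficients complete the proof.
\end{proof}

Relations require a nonabelian argument. Put $S(t,N) = \pi_1X(t,N)$. This is the free product of the groups $U_F(N)$, $F \in \Phi_t$, amalgamated along their intersections. For fixed $t$, its $2$-rank is bounded. Let
\[
J(t,N) = \mathrm{Ker}\big(S(t,N) \to \Gamma(N)\big) = \pi_1(V(t,N),1).
\]

\begin{proposition} \label{AbProp}
If $n \geq 4$, the transition maps of $J$ eventually have abelian image.
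\end{proposition}

\begin{proof}
Every subgroup of a flag group $U_F(N)$, $F \in \Phi_t$, has a canonical lift to $S(t,N)$. Write $x_{ij}(a)$ for the lift of $e_{ij}(a)$. We make three observations. Each holds after a transition map \eqref{TransEq}, and each uses only finitely many additional flags.

(i) \emph{The $x_{ij}$ generate $S$.} The lift of a coordinate flag group is generated by the $x_{ij}$, and all flags are conjugate. So it suffices to check that conjugation by generators of $\GL_n(\Q)$ takes each $x_{ij}$ into the group generated by all of them. This is clear for monomial matrices. For $e_{12}(a)$ and $(i,j) \neq (2,1)$, the computation takes place inside a coordinate flag group. For $x_{21}$, use $x_{21}(bb') = [x_{23}(b),x_{31}(b')]$. The same commutator formula now shows that the lifts of $U_E$ and $\theta U_E$ generate $S$, for any standard $E \neq 0,\Q^n$.

For a line $\lambda$, let $S_\lambda \leq S$ be generated by the lifts of those elements of the flag groups that fix $\lambda$ pointwise. Let $S^{(j)}$ be generated by the lifts of those whose $j$-th row and column agree with the identity matrix.

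(ii) \emph{$S_\lambda \cap J$ is central.} We may take $\lambda$ standard. A generator of $S^{(n)}$ lies in a common flag group with $U_\lambda$, and in another with $\theta U_\lambda$. Hence an element of $S^{(n)}$ normalizes the lifts of these two groups, and acts on them as its matrix does. By factoring each generator in a flag group, we can therefore write an element of $S_\lambda$ as $xu$, with $x \in S^{(n)}$ and $u$ in the lift of $U_\lambda$. If $xu \in J$, then $u=1$ and $x$ has trivial matrix. So $x$ is central by (i).

(iii) \emph{For $\lambda \neq \lambda'$, every $g \in P_{\lambda+\lambda'}$ has lifts in $S_\lambda$ and in $S_{\lambda'}$ which differ by a central element.} We may take $\lambda,\lambda'$ to be the last two coordinate lines, with sum $E$. Write $g=g_0u$ with $g_0 \in \Gamma_{n-2}$ and $u \in U_E$. The lift of $u$ lies in both groups. Since $n-1 \geq 3$, \eqref{TitsEq} gives lifts $x \in S^{(n)}$ and $y \in S^{(n-1)}$ of $g_0$. As in (ii), $x$ acts by its matrix on all the $x_{in}$ and $x_{ni}$. For $i \leq n-2$ we have
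\[
x_{i,n-1}(bb') = [x_{in}(b),x_{n,n-1}(b')], \qquad x_{n-1,i}(bb') = [x_{n-1,n}(b),x_{ni}(b')].
\]
So $x$ acts by its matrix on the lifts of $U_E$ and $\theta U_E$. By symmetry, so does $y$. Thus $y^{-1}x$ is central by (i).

We now combine these observations. Let $A(t,N)$ be the free product of the groups $P_\lambda(N)$, $\lambda \in \Lambda_t$, amalgamated along their intersections. The kernel of $A(t,N) \to \Gamma(N)$ is naturally the fundamental group of the base component of $W_n(t,N)$ (see \cite[Section 2]{AH}). There is a natural map $S \to A$. Given $t$, we successively choose $t_1,t_2,t_3$, and levels $N_0,N_1,N_2,N$, each a fixed multiple of a fixed power of the next, as follows.

First, by Proposition \ref{WProp}, we arrange that $J(t,N_0)$ dies in $A(t_1,N_1)$. Second, we arrange that for all $\lambda,\lambda' \in \Lambda_{t_1}$, the elements of $P_\lambda(N_1)$ have lifts in $S_\lambda(t_2,N_2)$, and the elements of $P_{\lambda+\lambda'}(N_1)$ have the lifts described in (iii). Third, we arrange that the centrality statements in (ii) and (iii), for these finitely many lines, hold in the image $\bar S$ of $S(t_2,N_2)$ in $S(t_3,N)$.

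By (ii), lifting defines homomorphisms $P_\lambda(N_1) \to \bar S/Z(\bar S)$. By (iii), they agree on intersections, so they extend to $A(t_1,N_1)$. The composite of this extension with $S(t,N_0) \to A(t_1,N_1)$ is the natural map, as one sees on generators. Hence $J(t,N_0)$ maps into $Z(\bar S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FirstThm}]
Put $G=\Gamma(N)$. We show by induction on $k \leq n-2$ that $G$ needs few cells in dimensions at most $k$. The case $k=1$ was noted after \eqref{TitsEq}.

Let $k=2$. By Proposition \ref{AbProp}, the transition maps of $J$ eventually factor through $J^{\mathrm{ab}} \subseteq H_1(V)$. So, by Corollary \ref{SmallCor}, the image of some $J(1,cN^e) \to S(t',N)$ has few generators. The quotient $T$ of $S(t',N)$ by the normal closure of this image has a presentation with few generators and relations. By \eqref{TitsEq}, the inclusion of $G'=\Gamma(c^2N^{2e})$ in $G$ lifts to a homomorphism $\sigma \colon G' \to T$.

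Take generating sets $\{x\}$ of $G$ and $\{y\}$ of $G'$ of bounded size. By \eqref{QuotEq}, there is a bounded set $\{w\}$ of defining relators for $G/G'$ in the generators $x$. Adjoin the letters $x$ to $T$, equate each generator of $T$ to a word in the $x$ with the same value in $G$, and impose the relations
\[
x^{\pm1}\sigma(y)x^{\mp1} = \sigma(x^{\pm1}yx^{\mp1}), \qquad w = \sigma(w).
\]
On the right hand sides, the words are evaluated in $G'$. In the resulting group, the image of $\sigma(G')$ is normal, and the quotient by it is a quotient of $G/G'$. So this group maps isomorphically onto $G$, as required.

Now let $3 \leq k \leq n-2$. Consider systems of nonnegatively graded complexes of $\Z\Gamma$-modules. Call such a system \emph{cheap} if its induced transition maps
\[
\Ind_{\Gamma(cN^e)}^{\Gamma(N)} M(t,cN^e) \to M(t',N)
\]
eventually factor through free complexes with few basis elements in degrees at most $k$. By Proposition \ref{ExtProp}, an extension of cheap systems is cheap.

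The system $C_*(V)$ is cheap, because $X$ has a model with boundedly many cells. The cone of $C_*(V) \to \Z$ is an iterated extension of a system with no homology in degrees at most $k$, which is cheap, and of the reduced homology modules of $V$ in degrees $b \leq k-1$, each placed in degree $b+1$. For these we use Corollaries \ref{MainCor} and \ref{SmallCor}. Up to a null subsystem, their transition maps eventually factor through trivial modules with few generators. By the induction hypothesis, such a module has a free resolution with few basis elements in degrees at most $k-1$. Since $b+1 \geq 1$, these systems are cheap too. Hence so are the cone and the constant system $\Z$.

We thus have $c,e$ with the following property. If $N_0=N$, $N_{s+1}=cN_s^e$, and $G_s=\Gamma(N_s)$, then for each fixed $s$ the projection
\begin{equation} \label{ProjEq}
\Z[G/G_{s+1}] \to \Z[G/G_s]
\end{equation}
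factors through a free $\Z G$-complex with few basis elements in degrees at most $k$. By \eqref{QuotEq}, there are free resolutions $D^s$ of $\Z$ over $\Z[G/G_s]$ with bounded ranks in these degrees. Choose $G$-equivariant chain maps $D^{s+1} \to D^s$ over the identity of $\Z$. In each degree $j \leq k$, the map $D^{s+1}_j \to D^s_j$ factors through a sum of boundedly many copies of \eqref{ProjEq}.

Filter $D^s$ by its terms of degrees $0,\dots,k$ and its tail. Repeated use of Proposition \ref{ExtProp} shows that $D^{k+2} \to D^0$ factors through a free $\Z G$-complex with few basis elements in degrees at most $k$. In the derived category this map is the identity of $\Z$. Proposition \ref{WallProp} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SecondThm}]
By the congruence subgroup property and the comparison of level with index \cite[Section 6.1]{LSe}, $L$ contains $\Gamma(N)$ for some $N$ with $\log N = O(1+\log i)$. Put $\Delta = L/\Gamma(N)$, so that $\log|\Delta| = O(1+\log i)$.

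By \cite{GKKL}, nonabelian finite simple groups other than ${}^2G_2(q)$ have uniformly bounded $2$-rank. The Ree groups that occur as sections of the groups $\SL_n(\F_p)$ have bounded order, since their $3$-subgroups have bounded rank. Using a composition series, we see that $d_2(\Delta)$ is polynomially bounded in $\log|\Delta|$. For fixed $k$, so is $d_k(\Delta_\ell)$ for each Sylow subgroup $\Delta_\ell$. The indices of the $\Delta_\ell$ have no common factor, so if $\Delta \neq 1$ then $\Z$ is a direct summand of $\bigoplus_{\ell \mid |\Delta|} \Z[\Delta/\Delta_\ell]$. By Proposition \ref{WallProp}, $d_k(\Delta)$ is polynomially bounded in $\log|\Delta|$. Together with Theorem \ref{FirstThm}, this gives \eqref{CellEq}.

In view of \eqref{CellEq}, to prove \eqref{TorEq} we need only bound the exponent of the torsion. By transfer, we may assume that $L=\Gamma(N)$. Let $r \geq 1$ bound the number of generators of $H_j(\Gamma(N),\Z)$. Let $A$ be the $\ell$-primary part of its torsion, and let $\ell^e$ be the largest power of $\ell$ dividing $N$. By Proposition \ref{HomProp}(b), the factors of $\SL_n(\Z/N\Z)$ at other primes act on $H_j(\Gamma(N),\Z) \otimes \Z_\ell$ through $\ell$-groups, and hence trivially. So $g=e_{12}(1)$ acts on $A$ with order dividing $\ell^e$.

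Let $a \leq e$ be maximal with $\phi(\ell^a) \leq r$, where $\phi$ is Euler's function. The module $(g^{\ell^a}-1)A$ has a filtration with one factor over $\Z_\ell[\zeta_{\ell^s}]$ for each $a<s \leq e$. That factor has rank at most $r<\phi(\ell^s)$ as an abelian group, so it is killed by $\ell$. Hence $\ell^eA$ is fixed by $g^{\ell^a}$, and thus by its normal closure $\Gamma(\ell^a)$. By transfer, the exponent of $A$ divides
\[
\ell^e \cdot |\SL_n(\Z/N\Z)| \cdot |H_j(\Gamma(\ell^a),\Z)_{\mathrm{tors}}|.
\]
Take $\ell$-parts and multiply over all $\ell$. The first two factors contribute at most $N^{n^2}$. In the third factor, the primes with $a=0$ contribute at most a constant. There are at most $2r$ other primes, since $\ell^a \leq 2r$. For each of them, the logarithm of the third factor is $O([\SL_n(\Z):\Gamma(\ell^a)]) = O(r^{n^2})$, by Hadamard's inequality applied in a cover of a fixed classifying space. This proves \eqref{TorEq}.
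\end{proof}

\section{Lower bounds} \label{SecLB}

Avramidi and Nguyen-Phan \cite{AN} showed that $\dim H_{n-1}(\Gamma_n(p^e),\Q)$ tends to infinity with $e$. So $n-2$ cannot be replaced by $n-1$ in Theorem \ref{FirstThm}. The example in \cite[Section 4]{Sh}, with $\mathrm{diag}(-1,-1,1,\dots,1)$ in place of $-I_4$, gives subgroups of index $i$ whose rank is at least a constant multiple of $\log i/\log\log i$. So the polylogarithmic form of \eqref{CellEq} cannot be improved either.

Finally, although $\SL_n(\Z)$ has arbitrarily deep finite index subgroups with two generators, it does not have arbitrarily deep ones with boundedly many relations.

\begin{proposition}
For $n \geq 3$ there is a $C$ such that every presentation of a finite index subgroup $L \leq \Gamma_n(N)$ has at least $\omega(N)-C$ relations.
\end{proposition}

\begin{proof}
We take coefficients in $\F_3$, and show that $\dim H^2(L) \geq \omega(N)-C$.

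For $p>3$, the group $\SL_n(\F_p)$ has an element of order $3$ with eigenvalues $\zeta,\zeta^{-1},1,\dots,1$. The second Chern class of the Brauer lift of the natural module is nonzero on the subgroup that it generates. So $H^4(\SL_n(\F_p),\Z)$ has $3$-torsion, and $H^3(\SL_n(\F_p)) \neq 0$. Inflating from the primes $p>3$ that divide $N$, we get a subspace $\Omega \subseteq H^3(\SL_n(\widehat\Z))$ of dimension at least $\omega(N)-2$. It restricts to zero on the closure $\widehat L$ of $L$.

The congruence subgroup property gives $\widetilde H^1=0$. We therefore have an exact sequence
\[
H^2(L) \to (\widetilde H^2)^{L} \to H^3(\widehat L) \to H^3(L),
\]
and a compatible one for $\SL_n(\Z)$. A subspace of $\Omega$ of bounded codimension dies in $H^3(\SL_n(\Z))$, and so lifts to $(\widetilde H^2)^{\SL_n(\Z)}$. These lifts map to zero in $H^3(\widehat L)$, so they come from $H^2(L)$.
\end{proof}

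\end{document}
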